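\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{Schr\"odinger operators with magnetic fields on curved surfaces:
factorisations of arbitrary order and isospectrality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ferapontov and Veselov classified the chains of first-order factorisations of
magnetic Schr\"odinger operators on a surface. We classify the factorisations
$P(L)=D'D$, $P(\tilde L)=DD'$ of all orders. There is exactly one new family,
which has order three and lives on surfaces with an extremal metric. It follows
that every differential operator intertwining a non-integrable Schr\"odinger
operator with another one comes from a Ferapontov--Veselov chain. On closed
surfaces of genus $g\geq2$ this holds without any assumption. Finally, on an Anosov
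surface with simple length spectrum, two magnetic Schr\"odinger operators have the
same eigenvalues, with finitely many exceptions, if and only if they are linked by
such a chain up to complex conjugation.
\end{abstract}

\section{Introduction}

The factorisation method of Darboux and Schr\"odinger replaces an operator $L=D'D$
by $\tilde L=DD'$. The two are intertwined, $DL=\tilde LD$, and so share their
non-zero eigenvalues. Ferapontov and Veselov \cite{FV} applied it to Schr\"odinger
operators with magnetic field $B$ and potential $U$ on a surface of Gaussian
curvature $K$. Their Theorem 2 lists all chains of first-order factorisations. One
step is possible when $U+B$ or $U-B$ is constant. Two steps require the middle
operator to have constant field and potential. Longer chains also require $K$ to be
constant.

It is natural to ask whether these restrictions come only from the use of
first-order factors. In dimension one, factorising polynomials of $L$ is a standard
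tool \cite{AIS}. On surfaces of constant curvature, Klishevich and Plyushchay
\cite{KP} found intertwiners of every order for certain non-constant fields.
Shemyakova \cite{Sh} proved that Darboux transformations on a single energy level
decompose into Laplace and Wronskian transformations. We know of no classification
of transformations acting on all levels at once.

After some preparation in section 2, we classify in section 3 all polynomial
factorisations on an arbitrary smooth surface (Theorem \ref{T1}). Besides the chains
of \cite{FV} there is one exceptional family.

In section 4 we consider arbitrary differential intertwiners. They all come from the
chains of \cite{FV} unless $L$ is integrable, and in particular on every closed
surface of genus $g\ge2$ (Theorem \ref{T2}). We show that this fails for $g=0,1$.

In section 5 we assume no intertwiner at all, only that the spectra agree up to
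finitely many eigenvalues. For Anosov metrics with simple length spectrum we prove
that factorisation and complex conjugation are the only causes of this
(Theorem \ref{T3}). The earlier results in this setting are uniqueness theorems: of
Guillemin and Kazhdan \cite{GK} for potentials, of Ceki\'c and Lefeuvre
\cite{CL,CL2} for connection Laplacians under additional assumptions, and of Dos
Santos Ferreira and Florentin \cite{DF} for magnetic Schr\"odinger operators in the
trivial bundle. We allow arbitrary potentials and two arbitrary line bundles.
Uniqueness then fails, and Theorem \ref{T3} describes exactly how.

\section{Laplace transformations with a spectral parameter}

Let $M$ be a connected oriented surface with a smooth metric, locally
$dz\,d\bar z/h^2$, and let $\Delta=4h^2\partial\bar\partial$. A
{\it Schr\"odinger operator} $L$ is the connection Laplacian of a Hermitian line
bundle $E$ with unitary connection, plus a smooth real potential $U$. If
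$\nabla,\bar\nabla$ are the covariant derivatives along
$\partial_z,\partial_{\bar z}$, the magnetic field is $B=2h^2[\nabla,\bar\nabla]$.

Let $\kappa$ be the bundle of $(0,1)$-forms with the Levi-Civita connection. The
bundle $E_j=E\otimes\kappa^j$ has magnetic field $B_j=B+jK$. In unitary frames define
$$
a=2h(\bar\nabla+j(\ln h)_{\bar z}):E_j\to E_{j+1},\qquad
b=-2h(\nabla-j(\ln h)_z):E_j\to E_{j-1}.
$$
These operators are mutually adjoint, and
\begin{equation}\label{comm}
ab-ba=2B_j\ \hbox{ on }E_j,\qquad L=ba+V,\quad V=U+B.
\end{equation}
They also act on sections of $\kappa^j$, and the Leibniz rule holds. For a real
function $f$ we have $abf=baf=-\Delta f$ and $(af)(bf)=-|df|^2$. Reversing the
orientation interchanges $a$ and $-b$ and changes the sign of $B$.

We let $\lambda$ act on differential operators by right multiplication by $L$. By
induction on the order, every differential operator from $E$ to $E_j$ is uniquely of
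the form
$$
\sum_{i\ge0}d_i(\lambda)a^i+\sum_{i>0}d_{-i}(\lambda)b^i,
$$
where the $d_i$ are polynomials whose coefficients are sections of powers of
$\kappa$. We enlarge this module by allowing, as denominators, monic polynomials in
$\lambda$ whose coefficients are smooth functions. The left action of $a,b$ extends
by the Leibniz rule. Expanding at $\lambda=\infty$, we give weight $1$ to $a,b$ and
weight $2$ to $\lambda$.

Define $w_j,\Pi_j,\theta_j$ for $j\in\mathbb Z$ by $w_0=\lambda-V$, $\Pi_0=1$ and
\begin{equation}\label{rec}
\Pi_{j+1}=\Pi_jw_j,\qquad w_j-w_{j-1}=-2B_j+\Delta\ln\Pi_j,\qquad
\theta_j=a\ln\Pi_j .
\end{equation}
Each $w_j=\lambda+O(1)$ is a ratio of real monic polynomials, and
$\theta_j=O(\lambda^{-1})$. This is the Laplace chain \cite{NV,FV} of $L-\lambda$.

\begin{lemma}\label{L1}
The module has a basis $\psi_j$, $j\in\mathbb Z$, such that $\psi_0$ is the identity
operator and
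\begin{equation}\label{lax}
a\psi_j=\psi_{j+1}+\theta_j\psi_j,\qquad b\psi_{j+1}=w_j\psi_j .
\end{equation}
Up to terms of lower weight, $\psi_j=a^j$ and $\psi_{-j}=\lambda^{-j}b^j$ for $j\ge0$.
\end{lemma}

{\it Proof.} By (\ref{comm}) and (\ref{rec}), on $E_j$ we have
$$
L_j:=b(a-\theta_j)-w_j=(a-\theta_j)b-w_{j-1},\qquad
(a-\theta_{j+1})w_j=w_j(a-\theta_j).
$$
Also $L_0\psi_0=0$. If $L_j\psi_j=0$, these identities show that
$\psi_{j+1}=(a-\theta_j)\psi_j$ and $\psi_{j-1}=w_{j-1}^{-1}b\psi_j$ satisfy
(\ref{lax}) and $L_{j\pm1}\psi_{j\pm1}=0$. The passage from $a^i,b^i$ to the $\psi_j$
is triangular with invertible diagonal. $\Box$

For any coefficient $c$, the relations (\ref{lax}) give
\begin{equation}\label{three}
ba(c\psi_j)=(bc)\psi_{j+1}+[cw_j+b(ac+c\theta_j)]\psi_j
+(ac+c\theta_j)w_{j-1}\psi_{j-1}.
\end{equation}

\section{Polynomial factorisations: local theory}

Let $L^{(k)}$ be the Schr\"odinger operator on $E_k$ with potential $U+2kB+k^2K$.
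Thus $L^{(k)}=ba+V^{(k)}$, where $V^{(k)}=V+2kB+k(k+1)K$. The chains of \cite{FV}
lead from $L$ to $L^{(k)}$ in the following cases:
\begin{itemize}
\item[(C0)] $k=0$;
\item[(C1)] $k=1$ and $U+B$ is constant;
\item[(C2)] $k=2$ and $U+B$, $B+K$ are constant;
\item[(C3)] $k\ge3$ and $U$, $B$, $K$ are constant.
\end{itemize}
We say that $L$ and $\tilde L$ are {\it linked by a chain} if, for one of the two
orientations, $\tilde L$ is gauge equivalent to $L^{(k)}$ and one of (C0)--(C3)
holds. The new case is
\begin{itemize}
\item[(E)] $k=3$, $K$ is not constant, $a^2K=0$, $B=-\frac32K$ and
$U=\frac{11}6K+{\rm const}$.
\end{itemize}

\begin{theorem}\label{T1}
Let $L,\tilde L$ be Schr\"odinger operators on $M$. Suppose that
$$
P(L)=D'D,\qquad P(\tilde L)=DD'
$$
for a non-constant polynomial $P$ and differential operators $D,D'$ of any order.
Then, after a choice of orientation and a gauge transformation,
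\begin{equation}\label{form}
\tilde L=L^{(k)},\qquad D=a^kG(L),
\end{equation}
where $G$ is a polynomial with constant coefficients and one of (C0)--(C3), (E)
holds. Conversely, in each of these cases $b^ka^k=P_k(L)$ and $a^kb^k=P_k(L^{(k)})$
for a polynomial $P_k$ of degree $k$.
\end{theorem}

{\it Proof. Step 1: intertwining.} Put $X=DL-\tilde LD$ and
$P=\sum_{n\le N}p_n\lambda^n$ with $p_N\neq0$. Then
$$
0=DP(L)-P(\tilde L)D=\sum_np_n\sum_{i<n}\tilde L^iXL^{n-1-i}.
$$
The principal symbol of the right-hand side is $Np_N|p|^{2N-2}\sigma(X)$, so $X=0$.
From now on we use only
\begin{equation}\label{hyp}
DL=\tilde LD,\qquad D'D=P(L),\qquad P\ne0.
\end{equation}

{\it Step 2: the symbol.} Let $n$ be the order of $D$. On the open set where
$\sigma_n(D)\ne0$ we have $\sigma_{2N-n}(D')\sigma_n(D)=p_N|p|^{2N}$. By continuity
this set is closed, so it is $M$. Since $|p|^2=\sigma(a)\sigma(b)$, for a suitable
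orientation
$$
\sigma_n(D)=\phi\,\sigma(a)^k|p|^{2m},\qquad k,m\ge0,\quad n=k+2m,
$$
where $\phi$ is an isomorphism from $E_k$ to the bundle of $\tilde L$. Identify the
two bundles by $\phi$. Then $D=a^kL^m$ modulo lower order, so $baD-Dba$ has order at
most $n$ by (\ref{comm}). The terms of order $n+1$ in $DL=\tilde LD$ now show that
the two connections coincide. Hence $|\phi|$ is constant. After rescaling $D$, the
identification is a gauge transformation and $\tilde L=ba+\tilde V$.

{\it Step 3: $D$ is a multiple of $\psi_k$.} (Compare \cite{Sh}.) Let $\tilde\psi_i$
be the basis of Lemma \ref{L1} for $\tilde L$, and write
$$
D=\sum_{j=r}^sc_j\psi_j,\qquad D'=\sum_{i=r'}^{s'}c_i'\tilde\psi_i .
$$
Every open set contains a smaller one on which each of these coefficients is either
zero or invertible. We work on such a set, with the extreme coefficients invertible.

Right multiplication by $D$ commutes with $\lambda$, so the elements
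$\varphi_i=\tilde\psi_iD$ satisfy (\ref{lax}) with $\tilde\theta_i,\tilde w_i$. In an
expansion in the $\psi_j$, the operator $a-\tilde\theta_i$ raises the highest index
by one, and $b$ lowers the lowest index by one. In both cases the extreme
coefficient is multiplied by an invertible element. So for every $i\in\mathbb Z$ the
extreme indices of $\varphi_i$ are $r+i$ and $s+i$, with invertible coefficients.
The extreme indices of
$$
\sum c_i'\varphi_i=D'D=P(\lambda)\psi_0
$$
are therefore $r+r'=0$ and $s+s'=0$, which forces $r=s$. Comparing the terms of
highest weight gives $s=k$. By density $D=G\psi_k$ on all of $M$. Here $G$ is the
coefficient of $a^k$ in $D$, so it is a monic polynomial in $\lambda$ whose
coefficients are functions.

{\it Step 4: absence of poles.} By (\ref{three}), the equation
$(\tilde L-\lambda)D=0$ gives
$$
bG=0,\qquad a(G\Pi_k)=0,\qquad w_k=\lambda-\tilde V .
$$
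The last equality and (\ref{rec}) give $\tilde V=V^{(k)}$. By the first two,
$G\bar G\Pi_k$ is holomorphic on $M$, where $\bar G$ has the conjugate coefficients.
Being real, it is a rational function $P_1(\lambda)$ independent of the point.

Let $f$ be a local antiholomorphic function and put $\lambda=f+\varepsilon$. On a
smaller open set each of $w_0,\dots,w_{k-1}$ is an integer power of $\varepsilon$
times an invertible power series in $\varepsilon$ with smooth coefficients. Since
$\partial f=0$, the function $\partial\ln w_j$ is a power series. The operator
$\bar\partial$ acts as $\bar\partial|_\varepsilon-f_{\bar z}\partial_\varepsilon$ and
preserves power series. Hence $\Delta\ln w_j$ has no pole at $\varepsilon=0$. By
(\ref{rec}), neither have $w_0,\dots,w_{k-1}$ and their product $\Pi_k$.

If the coefficients of $G$ were not constant, $G$ would have a non-constant local
antiholomorphic root $f$. Then $\Pi_k=P_1/(G\bar G)$ would have a pole at
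$\lambda=f$, which we have excluded. So $G$ and $\Pi_k$ do not depend on the point.

Now take for $f$ any root of $G$. As $f$ is constant, the same expansion shows that
the $\theta_j$ and their derivatives have no pole there. So the coefficients of
$$
D/G=\psi_k=(a-\theta_{k-1})\cdots(a-\theta_0)
$$
have no poles at the roots of $G$, and are polynomials in $\lambda$. This holds on a
dense set, hence everywhere. All of them except the leading one are
$O(\lambda^{-1})$, so they vanish. Thus $\psi_k=a^k$, which proves (\ref{form}). The
coefficient of $a^{k-1}$ gives $\theta_0+\dots+\theta_{k-1}=0$. As the $\Pi_j$ are
real, we conclude that
\begin{equation}\label{star}
\Pi_k\ \hbox{ and }\ \Pi_1\Pi_2\cdots\Pi_k\ \hbox{ do not depend on the point of }M.
\end{equation}
The direct statement now follows from the next proposition.

\begin{proposition}\label{P1}
If (\ref{star}) holds with $k\geq1$, then one of (C1)--(C3), (E) holds.
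\end{proposition}

{\it Proof.} Write $w_j=\lambda+u_j+v_j\lambda^{-1}+y_j\lambda^{-2}+\cdots$, so that
$u_j=-V^{(j)}$. By (\ref{rec}) and (\ref{star}), $v_j$ and $y_j$ vanish for
$j=-1,0,k-1,k$. Let $\delta^2$ denote the second difference in $j$. Then (\ref{rec})
gives the Toda equation $\delta^2w=\Delta\ln w-2K$, where
$$
\ln\frac w\lambda=\frac u\lambda+\frac{v-u^2/2}{\lambda^2}
+\frac{y-uv+u^3/3}{\lambda^3}+\cdots .
$$
In particular $\delta^2v=\Delta u$ and $\delta^2y=\Delta(v-u^2/2)$. Put
$$
\langle f\rangle=\sum_{j=0}^{k-1}f_j,\qquad t=j-\frac{k-1}2,\qquad
q=t^2-\frac{k^2-1}{12},\qquad e=(j+1)j(j-k+1)(j-k).
$$
Condition (\ref{star}) says that $\langle\ln w\rangle$ and $\langle t\ln w\rangle$
are constant on $M$. For $k=1,2$ it follows that $u_0,\dots,u_{k-1}$ are constant,
which gives (C1) and (C2).

Let $k\ge3$. We have $\langle q\rangle=\langle tq\rangle=0$ and $\delta^2e=12q$, and
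$q,e$ are even in $t$. The formulae for sums of powers give
$$
N:=\langle q^2\rangle=\frac{k(k^2-1)(k^2-4)}{180},\qquad
\langle q^3\rangle=\frac{k^2-16}{21}N,\qquad
\langle qe\rangle=-\frac{2(k^2+5)}7N .
$$
Summation by parts gives $\langle f\rangle=\frac12\langle q\,\delta^2f\rangle$ for
$f=v$ and $f=y$.

Write $u=\alpha+\beta t-Kq$. The order $\lambda^{-1}$ shows that $\alpha$ and $\beta$
are constant. If $K$ is constant we get (C3), so suppose it is not. Adding a constant
to $U$, we make $\alpha=0$. Then $v=-\frac1{12}e\,\Delta K$. At the order
$\lambda^{-2}$,
$$
\langle t(v-u^2/2)\rangle=N\beta K,\qquad
\langle v-u^2/2\rangle=-\tfrac N2(\Delta K+K^2).
$$
Hence $\beta=0$ and $\Delta K=f:=C-K^2$ for a constant $C$. It follows that
$$
\langle y\rangle=(|dK|^2+Kf)\Big(\frac{\langle qe\rangle}{12}
-\frac{\langle q^3\rangle}2\Big),\qquad
\langle uv\rangle=Kf\frac{\langle qe\rangle}{12},\qquad
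\langle u^3\rangle=-K^3\langle q^3\rangle .
$$
So the constancy of $\langle y-uv+u^3/3\rangle$ means that
$$
|dK|^2=Q(K):=C'-\nu\Big(CK-\frac{K^3}3\Big),\qquad \nu=\frac{k^2-16}{2k^2-11}.
$$
Applying $a$ and $b$ to $(aK)(bK)=-Q(K)$ we obtain
\begin{equation}\label{hess}
(a^2K)(bK)=(1+\nu)f\,aK,\qquad (b^2K)(aK)=(1+\nu)f\,bK .
\end{equation}
By (\ref{comm}), on any surface
\begin{equation}\label{bianchi}
ba^2K=-a(\Delta K+K^2),
\end{equation}
and here this vanishes. Applying $b$ to the first equation in (\ref{hess}) therefore
gives $(a^2K)(b^2K)=(1+\nu)(2KQ-f^2)$. Multiplying the two equations gives
$(a^2K)(b^2K)=(1+\nu)^2f^2$ wherever $dK\ne0$. Thus
$$
(1+\nu)\big[(2+\nu)f^2-2KQ\big]=0
$$
on an interval of values of $K$. The coefficient of $K^4$ is $(1+\nu)(2+\nu/3)$,
which is positive for $k\ge4$. So $k=3$ and $\nu=-1$. By (\ref{hess}), $a^2K=0$ where
$dK\ne0$. This also holds in the interior of the critical set, hence everywhere.
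Finally $u=-Kq$ gives $V=K/3$ and $B=-3K/2$, which is (E). $\Box$

\medskip
It remains to prove the converse in Theorem \ref{T1}. In the cases (C0)--(C3) the
functions $w_0,\dots,w_{k-1}$ are constant on $M$, so $\psi_k=a^k$ and
$b^ka^k=\Pi_k$. In the case (E), take $U=11K/6$. From $a^2K=0$ and (\ref{bianchi}) we
get $\Delta K=C-K^2$. Then $a|dK|^2=\Delta K\,aK$, so
$$
|dK|^2=\Phi(K):=C'+CK-K^3/3 .
$$
Substitution in (\ref{rec}) gives
$$
w_0=w_2=\lambda-\frac K3,\qquad
\Pi_3=w_0^2w_1=\lambda^3-\frac C3\lambda-\frac{C'}9 .
$$
Hence $\theta_2=-\theta_1$, and since $a^2w_0=b^2w_0=0$,
$$
\psi_3=(a+\theta_1)(a-\theta_1)a=\Big(a^2-\frac{a^2w_0}{w_0}\Big)a=a^3,\qquad
b^3\psi_3=(b^2w_0)\psi_2+\frac{b\Pi_3}{w_0}\psi_1+\Pi_3\psi_0=\Pi_3\psi_0 .
$$
In all cases (\ref{three}) gives $L^{(k)}a^k=a^kL$. Cancelling $a^k$ on the right in
$a^kb^ka^k=\Pi_k(L^{(k)})a^k$ completes the proof. $\Box$

\medskip
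{\bf Remark.} A composition of polynomial factorisations is again one. So on a
surface of non-constant curvature, a chain with steps of arbitrary orders can contain
only the operators $L^{(k)}$ with $|k|\le3$.

\medskip
{\bf Example 1.} The equation $a^2K=0$ says that the metric is {\it extremal} in the
sense of Calabi \cite{Cal}. Where $dK\neq0$ it has the form
$dK^2/\Phi(K)+\Phi(K)\,d\varphi^2$. The choice $\Phi=\frac13(K+1)^2(2-K)$,
$-1<K\le2$, with a suitable period of $\varphi$, gives a complete smooth metric on
the plane. On closed surfaces extremal metrics have constant curvature \cite{Cal}, so
(E) does not occur there. In the case (E) the rotation preserves $B$ and $U$, and its
Noether integral
\begin{equation}\label{noether}
(bK)a-(aK)b-\tfrac32K^2
\end{equation}
commutes with $L$.

\section{Intertwining operators and global geometry}

As in \cite{FV}, we call $L$ {\it integrable} if it commutes with a differential
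operator whose principal symbol is functionally independent of $|p|^2$. If $L$ is not
integrable, then subtracting powers of $L$ shows that every differential operator
commuting with $L$ is a polynomial in $L$.

\begin{theorem}\label{T2}
Let $DL=\tilde LD$ for a non-zero differential operator $D$ of any order. Suppose
that $L$ is not integrable, which is always so when $M$ is closed of genus $g\ge2$.
Then $L$ and $\tilde L$ are linked by a chain, and $D$ has the form (\ref{form}).
\end{theorem}

{\it Proof.} The non-zero operator $D^*D$ commutes with $L$, so (\ref{hyp}) holds
with $D'=D^*$. Steps 2--4 and Proposition \ref{P1} apply, and the integral
(\ref{noether}) excludes (E).

For $g\ge2$ we use the idea of Kolokoltsov \cite{Kol}. Let $F=\sum_{j=r}^sc_j\psi_j$
commute with $L$. By (\ref{three}), $bc_s=0$ and $a(c_r\Pi_r)=0$. So the Laurent
coefficients of $\bar c_s$ and $c_r\Pi_r$ at $\lambda=\infty$ are holomorphic
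sections of $\kappa^s$ and $\kappa^{-r}$ respectively. As $\deg\kappa=2-2g<0$, we
must have $s\le0\le r$. Then $F=c_0$ with $ac_0=bc_0=0$, so $F$ is a polynomial in
$L$. $\Box$

\medskip
For a generic metric on any surface the geodesic flow has no non-trivial polynomial
integrals \cite{KM}, so Theorem \ref{T2} then applies to every $L$.

The hypothesis cannot be dropped for $g=0,1$. On a flat torus, $\partial_x+W(x)$
intertwines the operators $-\Delta+W^2\mp W'$ for any real periodic $W$. On the sphere
even the change of magnetic charge is unbounded, as we now show.

\begin{proposition}\label{P2}
Let $k\ge3$. Then $a^kL=L^{(k)}a^k$ if and only if
$$
U+kB+\tfrac{k^2-1}3K={\rm const},\qquad a^2(2B+kK)=0,\qquad a^3K=0 .
$$
\end{proposition}

{\it Proof.} By (\ref{comm}), $a^kL=ba^{k+1}+a^kV+2\sum_{j=1}^ka^{k-j}B_ja^j$. Apply
the Leibniz rule and the identities $\sum_{j=1}^k\binom{k-j}i=\binom k{i+1}$ and
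$\sum_{j=1}^kj\binom{k-j}i=\binom{k+1}{i+2}$. We get
$a^kL=ba^{k+1}+\sum_{i=0}^k\binom ki(a^iH_i)a^{k-i}$, where
$$
H_i=U+kB+\frac{k^2-1}3K-\frac{(k+1)(i-1)}{2(i+1)}(2B+kK)
+\frac{(k+1)(k+2)(i-1)(i-2)}{6(i+1)(i+2)}K .
$$
Here $H_0=V^{(k)}$. The equations $a^iH_i=0$ for $i=1,2,3$ are equivalent to the
stated conditions, and they imply those for $i>3$. $\Box$

\medskip
For constant $K$ these are the intertwiners of \cite{KP}. There the underlying
commutation relations are imposed on all the bundles $E_j$ at once, which forces $K$
to be constant. For a single pair of operators it need not be.

\medskip
{\bf Example 2.} For $\epsilon>0$ consider the smooth metric on the sphere
$$
\frac{dx^2}{\Phi}+\Phi\,d\varphi^2,\qquad \Phi=(1-x^2)+\epsilon(1-x^2)^2,\quad |x|\le1 .
$$
Its curvature is $K=1+2\epsilon-6\epsilon x^2$. For a function of $x$, the operator
$a^i$ is proportional to $d^i/dx^i$, so $a^3K=0$. Take $E=\kappa^{-k/2}$, so that
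$B=-kK/2$, and $U=(k^2+2)K/6$. Then $a^kL=L^{(k)}a^k$ for every $k\geq3$. This changes
the Chern class by $2k$, whereas a chain on this surface changes it by at most $4$.

\medskip
{\bf Remark.} We do not classify the intertwiners of integrable operators. Already
for $\tilde L=L$ this would contain the classification of quantum integrable systems
on the sphere and the torus.

\section{Spectral properties: a converse to the factorisation method}

Let $M$ now be closed, with Anosov geodesic flow (for instance, $K<0$). Then $g\ge2$.
The length spectrum is {\it simple} if closed geodesics of equal length, iterates
included, differ at most by orientation. This is a generic property. We write
$\bar L$ for the complex conjugate of $L$. It acts on $E^{-1}$, has field $-B$ and
potential $U$, and has the same spectrum as $L$.

\begin{theorem}\label{T3}
Let $M$ be a closed oriented Anosov surface with simple length spectrum. Let
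$L,\tilde L$ be Schr\"odinger operators on arbitrary Hermitian line bundles over $M$.
Their spectra, counted with multiplicity, agree after the removal of finitely many
eigenvalues from each if and only if $\tilde L$ is linked by a chain with $L$ or with
$\bar L$.
\end{theorem}

Sufficiency is clear, since $a^k$ identifies the eigenspaces for which
$P_k(\lambda)\ne0$. For necessity, add a common constant so that both operators are
positive, and put $A=\sqrt L$, $\tilde A=\sqrt{\tilde L}$. Let
$\chi(\gamma),\tilde\chi(\gamma)$ be the holonomies along an oriented closed geodesic
$\gamma$. All pseudodifferential operators below are classical, and principal symbols
are regarded as functions on the unit sphere bundle $SM$. We call a smooth function on
$SM$ {\it essential} if its integral along some closed geodesic is non-zero.

We use the following known facts.
\begin{itemize}
\item[(F1)] A smooth function on $SM$ that is not essential is the derivative of a
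smooth function along the geodesic flow \cite{LMM}.
\item[(F2)] Non-zero functions on $M$ and non-exact $1$-forms are essential
\cite{GK,DS}.
\item[(F3)] A line bundle with unitary connection whose holonomy along every closed
geodesic is trivial is gauge equivalent to some $\kappa^k$
\cite[Theorems 3.1, 3.2]{Pat}.
\item[(F4)] If two Hermitian bundles with unitary connections over $SM$ have equal
traces of holonomy along all closed orbits, then a smooth unitary isomorphism
conjugates their parallel transports along the flow \cite[Theorem 1.3]{CL}.
\end{itemize}
Apply (F4) to sums of two line bundles. A non-zero matrix entry of the isomorphism is
parallel along the flow, and so has constant modulus by transitivity. Hence, for
holonomies of line bundles over $SM$,
\begin{equation}\label{alt}
\chi_1+\chi_2\equiv\chi_3+\chi_4\quad\Longrightarrow\quad
\chi_1\equiv\chi_3\ \hbox{ or }\ \chi_1\equiv\chi_4 .
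\end{equation}

\begin{lemma}\label{L2}
Let each of $\zeta_1(\gamma),\zeta_2(\gamma)$ be either $\int_\gamma r$ for an
essential function $r$, or $\chi'(\gamma)-1$ for a holonomy $\chi'\not\equiv1$. Then
$\zeta_1(\gamma)\zeta_2(\gamma)\ne0$ for some $\gamma$.
\end{lemma}

{\it Proof.} Replace $\int_\gamma r$ by $\exp(i\epsilon\int_\gamma r')-1$, where $r'$
is the real or imaginary part of $r$, whichever is essential, and $\epsilon$ is small.
So we may assume that $\zeta_j=\chi_j-1$ with $\chi_j\not\equiv1$. If
$\zeta_1\zeta_2\equiv0$, then $1+\chi_1\chi_2\equiv\chi_1+\chi_2$, contrary to
(\ref{alt}). $\Box$

\medskip
Write $A\sim A'$ if $WA-A'W$ is smoothing for some elliptic pseudodifferential $W$.
The next lemma is where the local theory enters.

\begin{lemma}\label{L3}
If $\chi\equiv\tilde\chi$, then $A\sim\tilde A+R$ for an operator $R$ of order at
most $-1$. If $L$ and $\tilde L$ are not linked by a chain, then $R$ can be chosen
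with essential principal symbol.
\end{lemma}

{\it Proof.} By (F3) we may assume that $\tilde L=ba+\tilde V$ acts on $E_k$, with
$k\ge0$. Expand $\psi_k$ at $\lambda=\infty$, replace $\lambda^{-i}$ by right
multiplication by $L^{-i}$, and sum asymptotically. This gives an elliptic operator
$W$ with principal symbol $\sigma(a)^k$. By (\ref{three}), $\tilde LW-WL$ corresponds
in the same way to
\begin{equation}\label{err}
f\psi_k+\theta_kw_{k-1}\psi_{k-1},\qquad f=w_k+b\theta_k+\tilde V-\lambda=O(1).
\end{equation}

Suppose that (\ref{err}) vanishes. Then $\Pi_k$ is constant on $M$ and
$w_k=\lambda-\tilde V$. By (\ref{rec}), $\tilde V=V^{(k)}$ and
$\Delta\ln(\Pi_1\cdots\Pi_k)=0$. As $M$ is closed, (\ref{star}) holds and (E) is
impossible. By Proposition \ref{P1} the operators are linked by a chain. In this case
$A\sim\tilde A$.

Suppose that (\ref{err}) does not vanish. Its two terms have leading weights of
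different parity, so they cannot cancel. Let $W^{-1}$ be a parametrix. Then
$Y=\tilde L-WLW^{-1}$ has order at most $0$, and its principal symbol has one of two
forms. Either it is a non-zero function on $M$, or it is $(a\eta)\sigma(b)$, where
$\eta$ is a non-constant Laurent coefficient of $\ln(\Pi_k/\lambda^k)$. The latter is
a constant multiple of the $1$-form $\bar\partial\eta$. This form is not exact, since
$\bar\partial\eta=d\eta'$ would make $\eta'$ antiholomorphic and hence constant. By
(F2), $\sigma(Y)$ is essential. Finally, $R=WAW^{-1}-\tilde A$ has order at most $0$
and satisfies $\tilde AR+R\tilde A+R^2=-Y$ modulo smoothing operators. So its order is
one less than that of $Y$, and its principal symbol is $-\sigma(Y)/2$. $\Box$

\medskip
We now recall the wave trace formula. Let $\gamma$ have length $T$, and let $-\gamma$
be the reversed geodesic. Take $\rho\in C_0^\infty(0,\infty)$ equal to $1$ near $T$,
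with no other length in its support. Let $\Xi$ be an operator of order $0$ that is
microlocally the identity near $\gamma$ and zero near $-\gamma$. Let $Q_t$ be a smooth
family of operators of order $-m$ with principal symbols $q_t$. The
Duistermaat--Guillemin formula \cite[Theorem 4.5]{DG}, applied with the amplitude
$\Xi Q_t$ (see \cite{CL} for bundles), states that as $\mu\to+\infty$
\begin{equation}\label{DG}
\int\rho(t)e^{i\mu t}\,{\rm Tr}\,(\Xi Q_te^{-it\tilde A})\,dt
=C_\gamma\tilde\chi(\gamma)e^{i\mu T}\mu^{-m}\frac1T\int_\gamma q_T+O(\mu^{-m-1}).
\end{equation}
Here $C_\gamma=C_{-\gamma}\ne0$ depends only on the metric. The integral is
$O(\mu^{-\infty})$ if the amplitude vanishes microlocally near $\pm\gamma$.

Let $A'$ be the square root of a Schr\"odinger operator, possibly perturbed by an
operator of negative order. Define, modulo $O(\mu^{-\infty})$,
$$
Z_\gamma(A')=\int\rho(t)e^{i\mu t}\,{\rm Tr}\,(\Xi e^{-itA'})\,dt .
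$$
This does not depend on $\Xi$. By Duhamel's formula and the cyclicity of the trace it
is invariant under $\sim$. Complex conjugation reverses the momenta in $\Xi$, so
$Z_\gamma(\bar A)=Z_{-\gamma}(A)$.

For $R$ of order at most $-1$ write $Z(R)=Z_\gamma(\tilde A+R)$. By Egorov's theorem
$e^{-it(\tilde A+R)}=Q_te^{-it\tilde A}$, where $Q_t$ is pseudodifferential with
asymptotic expansion
$$
\sum_{n\ge0}(-i)^n\int_{0\le\tau_1\le\dots\le\tau_n\le t}
R(\tau_1)\cdots R(\tau_n)\,d\tau,\qquad R(\tau)=e^{-i\tau\tilde A}Re^{i\tau\tilde A}.
$$
Put $c_\gamma=C_\gamma\tilde\chi(\gamma)e^{i\mu T}$. If $R'-R''$ has order $-l$ and
principal symbol $s$, then (\ref{DG}) gives
\begin{equation}\label{first}
Z(R')-Z(R'')=c_\gamma\mu^{-l}\Big(-i\int_\gamma s+O(\mu^{-1})\Big).
\end{equation}
This first variation is well known; see \cite{Flo,DF}. We also need the second one. If
$R_1,R_2$ have orders $-m_1,-m_2$ and principal symbols $r_1,r_2$, then
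\begin{equation}\label{second}
Z(R_1+R_2)-Z(R_1)-Z(R_2)+Z(0)
=c_\gamma\mu^{-m_1-m_2}\Big(-\int_\gamma r_1\int_\gamma r_2+O(\mu^{-1})\Big).
\end{equation}
Indeed, only the terms of the expansion containing both $R_1$ and $R_2$ survive, and
the leading ones have $n=2$.

\medskip
{\it Proof of Theorem \ref{T3}.} The wave traces of $A$ and $\tilde A$ differ by a
smooth function. Hence for every $\gamma$
\begin{equation}\label{iso}
Z_\gamma(A)+Z_{-\gamma}(A)=Z_\gamma(\tilde A)+Z_{-\gamma}(\tilde A).
\end{equation}
The leading terms give $\chi+\chi^{-1}\equiv\tilde\chi+\tilde\chi^{-1}$. By
(\ref{alt}), after replacing $L$ by $\bar L$ if necessary, we have
$\chi\equiv\tilde\chi$. Suppose that neither $L$ nor $\bar L$ is linked with
$\tilde L$. By Lemma \ref{L3}, $A\sim\tilde A+R_1$ with $r_1$ essential.

{\it Case 1: $\chi^2\not\equiv1$.} Apply (\ref{iso}) and (\ref{first}) to $\gamma$ and
to its double. We get
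$$
\chi(\gamma)^n\int_\gamma r_1+\chi(\gamma)^{-n}\int_{-\gamma}r_1=0,\qquad n=1,2 .
$$
So $(\chi(\gamma)^2-1)\int_\gamma r_1=0$ for all $\gamma$, contrary to Lemma \ref{L2}.

{\it Case 2: $\chi^2\equiv1$.} The first variation now cannot separate $\gamma$ from
$-\gamma$. However, the complex conjugate operators also have holonomy $\tilde\chi$.
So Lemma \ref{L3} gives $\bar A\sim\tilde A+R_2$ with $r_2$ essential, and
$\bar{\tilde A}\sim\tilde A+R_3$. Equation (\ref{iso}) becomes
$Z(R_1)+Z(R_2)=Z(0)+Z(R_3)$. Together with (\ref{second}) this gives
\begin{equation}\label{key}
Z(R_1+R_2)-Z(R_3)
=c_\gamma\mu^{-m_1-m_2}\Big(-\int_\gamma r_1\int_\gamma r_2+O(\mu^{-1})\Big).
\end{equation}

Let $S=R_1+R_2-R_3$ have order $-l\le-1$ and principal symbol $s$. If $l<m_1+m_2$,
then (\ref{first}) and (\ref{key}) show that $s$ is not essential. By (F1) there is an
operator $\Theta$ of order $-l$ such that $[\Theta,\tilde A]$ has principal symbol
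$s$. Conjugating $\tilde A+R_3$ by $1+\Theta$ adds $[\Theta,\tilde A]$ to $R_3$ modulo
order $-l-1$. This lowers the order of $S$ and does not change $Z(R_3)$.

After finitely many such steps $S$ has order at most $-m_1-m_2$. Let $s$ be its symbol
of that order. Then (\ref{first}) and (\ref{key}) give
$$
i\int_\gamma s=\int_\gamma r_1\int_\gamma r_2\qquad\hbox{for all }\gamma .
$$
Doubling $\gamma$ multiplies the left-hand side by $2$ and the right-hand side by $4$.
So both sides vanish for all $\gamma$, contrary to Lemma \ref{L2}. $\Box$

\medskip
{\bf Remark.} By Theorem \ref{T3}, the spectrum determines $L$ up to gauge and complex
conjugation unless $U+B$ or $U-B$ is constant. A chain of $k$ steps changes the Chern
class by $\pm k(2g-2)$. So if both bundles are trivial then $k=0$, and we recover the
two-dimensional case of \cite{DF}, where complex conjugation also has to be allowed.

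For non-trivial bundles uniqueness fails even on a fixed bundle. If $c_1(E)=g-1$, then
$a$ has index zero, so $ba$ and $ab$ are exactly isospectral \cite{FV}. The operator
$ba$ and the complex conjugate of $ab$ both act on bundles of degree $g-1$, with fields
$B$ and $-B-K$.

Some assumption on the metric is needed in Theorem \ref{T3}, since a non-trivial
isometry of $M$ produces other isospectral pairs. Theorem \ref{T2} needs no such
assumption for $g\geq2$.

\begin{thebibliography}{99}

\bibitem{AIS} A.A. Andrianov, M.V. Ioffe, V.P. Spiridonov, Higher-derivative
supersymmetry and the Witten index, Phys. Lett. A 174 (1993), 273--279.

\bibitem{Cal} E. Calabi, Extremal K\"ahler metrics, Seminar on Differential Geometry,
Ann. of Math. Studies 102 (1982), 259--290.

\bibitem{CL} M. Ceki\'c, T. Lefeuvre, The holonomy inverse problem, J. Eur. Math. Soc.
27 (2025), 2187--2250.

\bibitem{CL2} M. Ceki\'c, T. Lefeuvre, Isospectral connections, ergodicity of frame
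flows, and polynomial maps between spheres, arXiv:2209.11109.

\bibitem{DS} N.S. Dairbekov, V.A. Sharafutdinov, Some problems of integral geometry on
Anosov manifolds, Ergodic Theory Dynam. Systems 23 (2003), 59--74.

\bibitem{DF} D. Dos Santos Ferreira, B. Florentin, Magnetic spectral inverse problems
on compact Anosov manifolds, arXiv:2601.12058.

\bibitem{DG} J.J. Duistermaat, V.W. Guillemin, The spectrum of positive elliptic
operators and periodic bicharacteristics, Invent. Math. 29 (1975), 39--79.

\bibitem{FV} E.V. Ferapontov, A.P. Veselov, Integrable Schr\"odinger operators with
magnetic fields: factorisation method on curved surfaces, J. Math. Phys. 42 (2001),
590--607; arXiv:math-ph/0007034.

\bibitem{Flo} B. Florentin, Steklov isospectrality of conformal metrics,
arXiv:2501.15535.

\bibitem{GK} V. Guillemin, D. Kazhdan, Some inverse spectral results for negatively
curved 2-manifolds, Topology 19 (1980), 301--312.

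\bibitem{KP} S.M. Klishevich, M.S. Plyushchay, Nonlinear holomorphic supersymmetry on
Riemann surfaces, arXiv:hep-th/0202077.

\bibitem{Kol} V.N. Kolokoltsov, Geodesic flows on two-dimensional manifolds with an
additional first integral that is polynomial in the velocities, Math. USSR Izv. 21
(1983), 291--306.

\bibitem{KM} B. Kruglikov, V.S. Matveev, The geodesic flow of a generic metric does not
admit nontrivial integrals polynomial in momenta, Nonlinearity 29 (2016), 1755--1768.

\bibitem{LMM} R. de la Llave, J.M. Marco, R. Moriy\'on, Canonical perturbation theory
of Anosov systems and regularity results for the Livsic cohomology equation, Ann. of
Math. 123 (1986), 537--611.

\bibitem{NV} S.P. Novikov, A.P. Veselov, Exactly solvable two-dimensional
Schr\"odinger operators and Laplace transformations, Amer. Math. Soc. Transl. Ser. 2,
179 (1997), 109--132.

\bibitem{Pat} G.P. Paternain, Transparent connections over negatively curved surfaces,
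J. Mod. Dyn. 3 (2009), 311--333.

\bibitem{Sh} E. Shemyakova, Classification of Darboux transformations for operators of
the form $\partial_x\partial_y+a\partial_x+b\partial_y+c$, arXiv:1304.7063.

\end{thebibliography}
\end{document}
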